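\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\XX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Universality without Jacobian rigidity in the H\'enon family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every large period $p$ we describe a $p$-tupling renormalization of H\'enon maps on the whole range of Jacobians $0\le b\le 1$, without computer assistance. There is a one-dimensional and an area-preserving hyperbolic fixed point, and the infinitely renormalizable H\'enon maps form a curve from $b=0$ to $b=1$. In these universality classes the average Jacobian does not determine the geometry. For every $0<b\le1$ there is a continuum of maps with Jacobian $b$ whose Cantor sets are pairwise not smoothly conjugated. For reversible area-preserving maps there is exactly one modulus.
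\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An infinitely renormalizable map has an invariant Cantor set on which it acts as an adding machine. For unimodal maps of bounded type the small scale structure of this set is understood. It is \emph{universal}: the limit of the renormalizations depends only on the combinatorics. It is also \emph{rigid}: the conjugation between two such sets is smooth. The H\'enon family
$$(x,y)\mapsto(y,\;y^2-a-bx)$$
connects the unimodal maps, $b=0$, with area-preserving maps, $b=1$. One would like to know what happens to universality and rigidity on the way.

Near $b=0$, renormalization was developed in \cite{CEK,CLM} for period doubling and in \cite{H} for any stationary combinatorics. The renormalizations converge to the one-dimensional fixed point. At $b=1$, Eckmann, Koch and Wittwer \cite{EKW} obtained a different period doubling fixed point by a computer-assisted proof. Numerical work indicates conservative fixed points of other periods \cite{Me}, and a crossover from conservative to dissipative scaling \cite{Z}.

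Gambaudo and Tresser conjectured that an infinitely renormalizable quadratic polynomial of bounded type continues, for $0\le b<1$, to an analytic curve of infinitely renormalizable H\'enon maps with the same renormalization limit. See \cite{GT} and, for this formulation, \cite{Y}. Away from $b=0$, Yang \cite{Y} used the a priori bounds of \cite{CLPY} to prove convergence under a regularity hypothesis, which can in principle be checked in finite time.

We establish the whole picture for one combinatorial type of each large period $p$. It is the type in which the critical orbit of $y^2-a$ has the signs $-,+,\dots,+,-$ before it returns. In particular, the conjecture of Gambaudo and Tresser holds for these types. Theorem \ref{hyp} gives

\medskip\noindent
{\bf Universality for all Jacobians.} {\it For every large $p$ there is a continuous function $a_p$ on $[0,1]$, analytic on $[0,1)$, such that the H\'enon map with parameters $(a_p(b),b)$ is infinitely renormalizable with period $p$. For $b<1$ its renormalizations converge to the one-dimensional fixed point. For $b=1$ they converge to a hyperbolic area-preserving fixed point. The two fixed points are joined by an invariant curve which attracts all these maps uniformly.}
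\medskip

We turn to rigidity. As in \cite{CLM,GJM}, we consider the conjugation which matches the tips of the two Cantor sets. We call it smooth if it extends to a $C^1$ diffeomorphism between neighborhoods.

Strongly dissipative maps with different average Jacobians are not smoothly conjugated \cite{CLM,H}. Gaidashev, Johnson and Martens \cite{GJM} conjectured that, for period doubling, the Jacobian is the only obstruction. They proved this for area-preserving maps in the universality class of \cite{EKW}. Their proof uses a computed fact, which they describe as an unexplained coincidence: the only stable direction which contracts too slowly consists of changes of coordinates. We show that no explanation can be independent of the combinatorics. Jacobian rigidity fails in our classes, for conservative and for dissipative maps. Theorem \ref{nonrig} gives

\medskip\noindent
{\bf Failure of Jacobian Rigidity.} {\it For every large $p$ and every $0<b\le 1$ there are a real polynomial $g$ and an analytic family
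$$(x,y)\mapsto(y,\;y^2-a(s)-sg(y)-bx),\qquad |s|\le s_0,$$
of infinitely renormalizable maps, with the same combinatorics and the same renormalization limit, no two of which have smoothly conjugated Cantor sets. For $b=1$ and for small $b$ one can take $g(y)=y^3$.}
\medskip

In the conservative case we determine what replaces rigidity. Theorem \ref{class} gives

\medskip\noindent
{\bf Classification of Area-preserving Maps.} {\it Take a reversible area-preserving map in the universality class, close to the fixed point. Its Cantor set is smoothly conjugated to that of exactly one map of the cubic family, and the conjugation is $C^{1+1/3}$.}
\medskip

So the universality class splits into a one-parameter family of rigidity classes. This is one of the patterns described in \cite{MPW}. Our threshold for $p$ is not explicit, and the results say nothing about period doubling itself.

The mechanism is the following. The Cantor sets follow a homoclinic tangency of a saddle with multiplier $\Lambda$, and the scaling factor $\sigma$ has order $\Lambda^{-p}$. A smooth conjugation forces a certain cross ratio of the $n$-th renormalizations of the two maps to agree up to $(C\sigma)^n$. But $\sigma$ reacts to a change of $\Lambda$ with a gain of $p$. This creates a stable direction with a rate of order $p\sigma$, which the cross ratio detects.

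Several ingredients are borrowed. One-dimensional fixed points of large period were built from the Chebyshev polynomial in \cite{EEW}. It is classical that return maps near a tangency rescale to H\'enon maps \cite{PT,MR}, and a cubic correction appears in \cite{DGG}. Eliminating intermediate points of an orbit is the usual renormalization of generating functions \cite{EKW,Mac}. Solving for orbits with prescribed signs is the method of \cite{AA}. A curve of tangencies for all Jacobians was obtained with a computer in \cite{AI}, and the itinerary we use was studied numerically in \cite{SDM}. We construct our tangency by hand. Section \ref{classes} follows the strategy of \cite{GJM}: remove a change of coordinates, then compare the rate of convergence with the contraction rates of the rescalings.

\section{Preliminaries}

Let $\D_r=\{z\in\C:|z|<r\}$. Let $\mathcal B$ be the Banach space of bounded holomorphic functions on $\D_{10}^2$ which vanish at the origin. We describe a map by the recurrence which its orbits satisfy. To $a,b\in\C$ and $W\in\mathcal B$ associate
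\begin{equation}\label{E}
E(u,v,w)=w+bu-v^2+a+W(v,w)+b\int_0^u\partial_2W(s,v)\,ds,
\end{equation}
and write $E=(a,b,W)$. With $T=1+\partial_2W$ we have
\begin{equation}\label{twist}
E_w=T(v,w),\qquad E_u=b\,T(u,v).
\end{equation}
Conversely, (\ref{twist}) forces the form (\ref{E}).

An \emph{orbit} is a sequence in $\D_9$ with $E(x_{n-1},x_n,x_{n+1})=0$. For small $W$ this defines a map $F(x_0,x_1)=(x_1,x_2)$ on an open subset of $\D_9^2$, which is injective if $b\ne0$. We refer to both $E$ and $F$ as the map. It multiplies the form $T\,dx_0\wedge dx_1$ by $b$, so its average Jacobian is $b$. For $W=g(v)$ it is $F(x,y)=(y,y^2-a-g(y)-bx)$.

The map is \emph{reversible} if $b=1$ and $T$ is symmetric, that is, $E(u,v,w)=E(w,v,u)$. A change of the variable $x$ acts by
$$\chi^*E(u,v,w)=\chi'(v)\,E(\chi(u),\chi(v),\chi(w)).$$
This preserves (\ref{twist}) and reversibility, and $\chi\times\chi$ conjugates the two maps.

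Unless stated otherwise, $C$ and the constants in $O(\cdot)$ and $\asymp$ do not depend on $p$ or on the map. Estimates on holomorphic functions are always obtained on domains somewhat larger than the stated ones. By the Cauchy inequalities they may therefore be differentiated, also with respect to $E$. Put $\kappa=0.9$.

\begin{lem}\label{tri}
Let $J$ be a finite or infinite tridiagonal matrix with $|J_{ii}|\ge1$ and $|J_{i,i-1}|+|J_{i,i+1}|\le\kappa|J_{ii}|$. Then $J$ has an inverse on $\ell^\infty$ of norm at most $10$, and $|(J^{-1})_{ij}|\le10\kappa^{|i-j|}$.
\end{lem}

\begin{proof}
Divide each row by its diagonal entry and use the Neumann series.
\end{proof}

The next Proposition is proved in the Appendix.

\begin{prop}\label{tang}
There are H\'enon maps $\bar E_b=(\bar a(b),b,0)$ with orbits $\bar x(b)\in\ell^\infty(\Z)$, real analytic in $b\in[0,1]$, such that
\begin{itemize}
\item[1)] $|\bar x_0|\le\frac14$, and $\frac58(1+b)\le|\bar x_n|\le4.02$ for $n\neq0$.
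\item[2)] $\bar x_{\pm1}<0$, and $\bar x_n>0$ for $|n|\ge2$.
\item[3)] $\bar a(0)=2$, and $\bar x_{-n}(1)=\bar x_n(1)$.
\item[4)] For $\bar E_b$, the function $G$ defined below satisfies $G=G'=0$, $G''<0$ and $\partial_aG>0$ at $t=\bar x_0$.
\end{itemize}
\end{prop}

Let $E$ be near $\bar E_b$ and $t$ near $\bar x_0$. By 1) and Lemma \ref{tri}, the recurrence at the times $n\ne0$ has a unique solution $x_n(t)$ near $\bar x$ with $x_0(t)=t$. The \emph{splitting function} is
$$G(t)=E(x_{-1}(t),t,x_1(t)).$$
Let $\beta$ be the constant orbit near the larger root of $x^2-(1+b)x=\bar a(b)$. Lemma \ref{tri}, applied to $x_n(t)-\beta$ for $|n|\ge2$, gives $x_n(t)=\beta+O(\kappa^{|n|})$. The unstable multiplier $\Lambda$ of $\beta$ satisfies
$$\Lambda+b/\Lambda=-E_v(\beta,\beta,\beta)/T(\beta,\beta).$$
At $\bar E_b$ we have $\Lambda\ge5/4$. By 4), the maps near $\bar E_b$ for which $G$ has a double zero form a holomorphic graph $a=\bar\alpha(b,W)$. This is the \emph{tangency locus}.

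\section{Renormalization}

Choose small constants $\delta_1\gg\delta_0\gg\delta\gg\eps$ and a thin complex neighborhood $\Omega$ of $[0,1]$. Let
$$\NN=\{(a,b,W):b\in\Omega,\ |a-\bar a(b)|<\delta,\ \|W\|<\eps\},$$
and let $U$ be the disk of radius $\delta_0$ about $\bar x_0(b)$. From now on $p$ is large.

Take $E\in\NN$ and $t,t'\in U$. The sequence $x_j(t)$, $0\le j\le p/2$, followed by $x_{j-p}(t')$, $p/2<j\le p$, solves the recurrence up to $O(\kappa^{p/2})$. By Lemma \ref{tri} and the contraction principle there is an exact solution $\phi_j(t,t')$, with $\phi_0=t$ and $\phi_p=t'$, within $O(\kappa^{p/2})$ of it. The solution is unique within distance $\delta_1$, and it is holomorphic in all the data. Define
$$E^{(p)}(u,v,w)=E(\phi_{p-1}(u,v),v,\phi_1(v,w)).$$
This is the recurrence satisfied by every $p$-th point of an orbit. By construction,
\begin{equation}\label{limit}
\phi_j=\beta+O(\kappa^{\min(j,p-j)}),\qquad E^{(p)}(u,v,w)=G(v)+O(\kappa^{p/2}).
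\end{equation}

\begin{lem}\label{dec}
Let $J$ be the Jacobian matrix of the equations for $\phi_1,\dots,\phi_{p-1}$, and put
$$T^{(p)}=\frac1{\det(-J)}\prod_{j=0}^{p-1}T(\phi_j,\phi_{j+1}).$$
Then $E^{(p)}_w=T^{(p)}(v,w)$ and $E^{(p)}_u=b^pT^{(p)}(u,v)$. Moreover $|T^{(p)}|\asymp|\Lambda|^{-p}$, and $T^{(p)}>0$ for real data.
\end{lem}

\begin{proof}
The off-diagonal entries of $J$ are $T(\phi_j,\phi_{j+1})$ and $bT(\phi_{j-1},\phi_j)$. Cramer's rule gives
$$T(\phi_0,\phi_1)\,\partial_2\phi_1=T^{(p)},\qquad T(\phi_{p-1},\phi_p)\,\partial_1\phi_{p-1}=b^{p-1}T^{(p)}.$$
This proves the identities.

Next, $\partial_2\phi_1=\varrho_1\cdots\varrho_{p-1}$, where $\varrho_0=0$ and $\varrho_j=-E_w/(E_v+E_u\varrho_{j-1})$, evaluated at $(\phi_{j-1},\phi_j,\phi_{j+1})$. This recursion maps the unit disk into itself and contracts it by the factor $\kappa$. Its values are bounded away from $0$. With the coefficients at $\beta$, its fixed point is $1/\Lambda$. So (\ref{limit}) gives $\sum_j|\Lambda\varrho_j-1|\le C$, and the estimate follows. For real data only $\varrho_1$ and $\varrho_{p-1}$ are negative.
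\end{proof}

By (\ref{limit}) and Proposition \ref{tang}(4), the equation $E^{(p)}_v(c,c,c)=0$ has a unique solution $c$ with $|c-\bar x_0|<\delta_0/2$. Evaluating at $(c,c,c)$, put
$$m=E^{(p)},\qquad K=-\tfrac12E^{(p)}_{vv},\qquad\tau=T^{(p)},\qquad\sigma=\tau/K.$$
Then $|K|\asymp1$ and $|\sigma|\asymp|\tau|\asymp|\Lambda|^{-p}\le\kappa^p$. For real $E$ the numbers $\sigma,\tau$ are positive. The \emph{renormalization} of $E$ is
\begin{equation}\label{R}
RE(u,v,w)=\frac1{\sigma\tau}E^{(p)}(c+\sigma u,c+\sigma v,c+\sigma w).
\end{equation}
It is defined on $\D_{20}^3$, and it is normalized: its derivatives $\partial_v$, $\partial_v^2$, $\partial_w$ at the origin are $0,-2,1$. The operator $R$ preserves reality and reversibility. By Lemma \ref{dec},
$$RE=(a',b^p,W'),\qquad a'=m/(\sigma\tau).$$
Expand $E^{(p)}(c,x,x')=E^{(p)}(c,x,c)+\int_c^{x'}T^{(p)}(x,s)\,ds$ at $c$. The derivatives of $\log T^{(p)}$ are bounded, by Lemma \ref{dec}. Hence, on $\D_{20}^2$,
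\begin{equation}\label{V}
W'=\sigma V+O(\sigma^2),\qquad V=q\,v^3+t_1\,vw+\tfrac12t_2\,w^2,
\end{equation}
where $q=E^{(p)}_{vvv}/6K$ and $t_i=\partial_i\log T^{(p)}$ are taken at $c$. These coefficients are uniformly bounded holomorphic functions on $\NN$.

A map with $b\in[0,1]$ is \emph{infinitely renormalizable} if $R^nE\in\NN$ for all $n\ge0$. These maps form the set $\WW^s$, with slices $\WW^s_b$.

\begin{thm}\label{hyp}
For every large $p$ the following holds.
\begin{itemize}
\item[1)] $\WW^s$ is a graph $a=\alpha(b,W)$ over $[0,1]\times\{\|W\|<\eps\}$. The function $\alpha$ is continuous, holomorphic in $W$, analytic for $b<1$, and real on real data. It satisfies $\alpha=\bar\alpha+O(\kappa^{p/2})$.
\item[2)] There is a continuous curve of real maps $E^*_b\in\WW^s_b$, $0\le b\le1$, with $RE^*_b=E^*_{b^p}$. The map $E^*_1$ is reversible. For every $E\in\WW^s_b$,
$$\|R^nE-E^*_{b^{p^n}}\|\le C2^{-n}.$$
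\item[3)] $E^*_0$ and $E^*_1$ are hyperbolic fixed points. Within the slices $b=0$ and $b=1$ each has one unstable eigenvalue, of order $\Lambda^{2p}$. The eigenvalue transversal to the slice is $0$ at $E^*_0$ and $p$ at $E^*_1$.
\end{itemize}
\end{thm}

The curve in the Introduction is $a_p(b)=\alpha(b,0)$.

\begin{proof}
By (\ref{limit}), $m$ is within $O(\kappa^{p/2})$ of the critical value of $G$. So, for fixed $b$ and $W$, the derivative $\partial_am$ is close to a nonzero constant, and $m$ has a zero with $|a-\bar a(b)|<\delta/4$.

Consider continuous functions $\alpha(b,W)$, holomorphic in $W$, with $|\alpha-\bar a(b)|\le\delta/2$. The map $RE$ lies on the graph of $\alpha$ exactly when
$$\Phi(a):=m-\sigma\tau\,\alpha(b^p,W')=0.$$
The second term is holomorphic in $a$ and is $O(\kappa^{2p})$. Hence $\Phi$ has a unique zero $\Gamma\alpha(b,W)$, this zero is within $\delta/2$ of $\bar a(b)$, and
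$$|\Phi(a)|\asymp|a-\Gamma\alpha(b,W)|.$$
It follows that $\Gamma$ contracts the uniform distance by a factor $O(\kappa^{2p})$. Let $\alpha$ be its fixed point. Its graph is invariant, and
\begin{equation}\label{expand}
|a'-\alpha(b^p,W')|\asymp|\sigma\tau|^{-1}\,|a-\alpha(b,W)|.
\end{equation}
So every map off the graph leaves $\NN$. On the graph $m=O(\kappa^{2p})$, which gives the comparison with $\bar\alpha$.

The set of $b\in\D_1$ with $b^{p^n}\in\Omega$ for all $n\ge0$ is an open neighborhood of $[0,1)$, invariant under $b\mapsto b^p$. The same construction works over this set with functions holomorphic in $b$. This proves 1).

In the coordinate $W$, the restriction $R:\WW^s_b\to\WW^s_{b^p}$ is a holomorphic map $R_b$ of size $O(\kappa^p)$. Its derivative is therefore $O(\kappa^p)$ as well. So the operator on continuous curves $b\mapsto W_b$ given by
$$(W_b)\mapsto\big(R_{b^{1/p}}W_{b^{1/p}}\big)$$
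is a contraction. It preserves reality, and reversibility at $b=1$. Its fixed point gives 2).

In the slices $b=0,1$ use the coordinates $(a-\alpha,W)$. Then $DR$ is triangular, with diagonal blocks given by (\ref{expand}) and by $DR_b$. Transversally, $R$ acts by $b\mapsto b^p$. This proves 3).
\end{proof}

\section{The Cantor Set}

For $E\in\WW^s$ write $E_n=R^nE$ and $b_n=b^{p^n}$. Let $F_n$ and $T_n$ be the map and the function $T$ belonging to $E_n$. The \emph{branches} of $E$ are
$$\psi_j(X,X')=(\phi_j,\phi_{j+1})(c+\sigma X,c+\sigma X'),\qquad0\le j<p.$$
They map $\D_{20}^2$ into $\D_5^2$, and
\begin{equation}\label{perm}
F\circ\psi_j=\psi_{j+1}\quad(j<p-1),\qquad F\circ\psi_{p-1}=\psi_0\circ F_1,
\end{equation}
the last identity wherever $F_1$ is defined. From Lemma \ref{dec} and the invariant form we get
\begin{equation}\label{branch}
\|D\psi_j\|\le C|\sigma|,\qquad\det D\psi_j=b^j\sigma^2\tau\,\frac{T_1}{T\circ\psi_j}.
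\end{equation}
For a word $\mathbf j=j_1j_2\dots$ in the letters $0,\dots,p-1$, let
$$\Psi^n_{\mathbf j}=\psi_{j_1}(E_0)\circ\dots\circ\psi_{j_n}(E_{n-1}),\qquad h_E(\mathbf j)=\lim_{n\to\infty}\Psi^n_{\mathbf j}(0).$$

\begin{thm}\label{cantor}
If $E\in\WW^s$ is real and $b>0$, then $h_E$ is a homeomorphism onto an invariant Cantor set $\OO_E\subset\R^2$. It conjugates the $p$-adic adding machine to $F$.
\end{thm}

\begin{proof}
The branch $\psi_0$ is injective, because $\partial_2\phi_1$ is close to $\tau$ in ratio on its domain. Since $F$ is injective, so are all $\psi_j$. If the images of $\psi_i$ and $\psi_j$ met, with $i<j$, then so would those of $\psi_0$ and $\psi_{j-i}$. But the first coordinate has modulus below $0.4$ on the first image and above $0.5$ on the second. So the images are disjoint. Since the branches contract, $h_E$ is a homeomorphism onto a Cantor set. By (\ref{perm}) and induction, $F(h_E(\mathbf j))=h_E(\mathbf j+1)$ for words with a letter other than $p-1$. The remaining word follows by continuity.
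\end{proof}

The \emph{tip} is $h_E(00\dots)$. It is defined for all $E\in\WW^s$ and is holomorphic in $W$. Let $(x^n_k)_{k\in\Z}$ be the orbit of the tip of $E_n$, so that $(x^n_k,x^n_{k+1})=h_{E_n}(k)$. With the data of $E_n$,
\begin{equation}\label{tiporbit}
x^n_{kp+j}=\phi_j(c+\sigma x^{n+1}_k,\;c+\sigma x^{n+1}_{k+1}).
\end{equation}
Write $\Psi^n=\Psi^n_{00\dots}$, $\Sigma_n=\prod_{i<n}\sigma(E_i)$ and $\Theta_n=\prod_{i<n}\tau(E_i)$. The matrices $D\psi_0$ are lower triangular, and their product is
\begin{equation}\label{Psi}
D\Psi^n=\Sigma_n\begin{pmatrix}1&0\\O(1)&\Theta_n\,T_n/(T\circ\Psi^n)\end{pmatrix}.
\end{equation}

\begin{lem}\label{tip}
We have $\partial_vE_n(x^n_{-1},x^n_0,x^n_1)=O(b_n)$. If $E$ is reversible, then $x^n_{-k}=x^n_k$.
\end{lem}

\begin{proof}
Call the derivative $\gamma_n$. In
$$E^{(p)}_v=E_v+E_u\,\partial_2\phi_{p-1}+E_w\,\partial_1\phi_1$$
both $E_u$ and $\partial_1\phi_1$ are $O(b)$. Hence $\gamma_n=\tau(E_n)\gamma_{n+1}+O(b_n)$. The $\gamma_n$ are bounded, so $\gamma_n=O(b_n)$.

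In the reversible case $\phi_j(t,t')=\phi_{p-j}(t',t)$, by uniqueness. By (\ref{tiporbit}), the bounded numbers $d_n=\sup_k|x^n_k-x^n_{-k}|$ satisfy $d_n\le C\kappa^pd_{n+1}$. So they vanish.
\end{proof}

\begin{rem}
For $b=0$ a real $E\in\WW^s$ defines a unimodal map $f$ close to $y^2-2$. By Lemma \ref{tip}, its critical orbit is the orbit of the tip, which is bounded and recurrent. So $f$ maps an interval around this orbit into its interior, and $R$ is the usual unimodal renormalization. For $0<b<1$ and large $n$, the map $F_n$ is close to such a map and has a trapping rectangle. Thus $F$ has periodic disks of period $p^n$ for all large $n$.
\end{rem}

In general the derivative of a map is not determined by its values on a Cantor set. The next Lemma shows that it is in our case. It is related to the absence of invariant line fields proved in \cite{CLM,H,L}.

\begin{lem}\label{span}
Let $E\in\WW^s$ be real, with $0<b<1$ or reversible. Two $C^1$ maps which agree on $\OO_E$ have the same derivative at every point of $\OO_E$.
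\end{lem}

\begin{proof}
Let $L(z)$ be the set of limit directions of secants through two distinct points of $\OO_E$ which tend to $z$. These sets are nonempty, have a closed graph, and are invariant under $DF$. The two derivatives agree on every direction in $L(z)$. All orbits are dense, so it suffices to find one point where $L$ contains two directions.

Suppose $E$ is reversible. The images of the tip under $F^{p^n}$ and $F^{-p^n}$ are distinct and tend to the tip. By Lemma \ref{tip} they have the same first coordinate. On the other hand $|x^n_1-x^n_0|\asymp1$, so by (\ref{Psi}) the secant from the tip to its image under $F^{p^n}$ has bounded slope. This gives two directions at the tip.

Suppose $b<1$ and $L$ consists of one direction everywhere. Then $L$ is a continuous invariant line field. By unique ergodicity, $\frac1k\log\|DF^k|L\|$ converges uniformly to a constant $\lambda$. By Lemma \ref{tip},
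$$DF_n^2(x^n_{-1},x^n_0)=\begin{pmatrix}0&1\\O(b_n)&O(1)\end{pmatrix}\begin{pmatrix}0&1\\O(b_n)&O(b_n)\end{pmatrix}=O(b_n).$$
The map $\Psi^n$ conjugates $F_n$ to $F^{p^n}$. Its derivative and the inverse of its derivative grow at most exponentially in $n$. Hence $\lambda\le\frac12\log b<0$, and some iterate of $F$ contracts $L$ by a factor $4$ everywhere. By compactness this iterate halves the distance between all sufficiently close points of $\OO_E$. That is impossible for an adding machine.
\end{proof}

\section{Non-rigidity}

\begin{defn}
Two real maps $E,\tilde E\in\WW^s$ with positive Jacobians are \emph{smoothly conjugated} if $h=h_{\tilde E}\circ h_E^{-1}$ extends to a $C^1$ diffeomorphism between neighborhoods of $\OO_E$ and $\OO_{\tilde E}$.
\end{defn}

\begin{thm}\label{nonrig}
There is $b_*>0$ such that the following holds for every large $p$. For each $0<b\le1$ there are a real polynomial $g(v)$ and $s_0>0$ such that no two of the maps in $\WW^s_b$ with $W=sg$, $|s|\le s_0$, are smoothly conjugated. If $b=1$ or $b\le b_*$, one can take $g=v^3$ and $s_0=10^{-3}p^{-2}$.

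Moreover, the H\'enon map in $\WW^s_1$ is not smoothly conjugated to its renormalization limit $E^*_1$.
\end{thm}

The proof compares an upper and a lower bound for one quantity. Along the orbit of the tip put $e_k=E_v(x_{k-1},x_k,x_{k+1})$ and $\theta_k=T(x_k,x_{k+1})$. Define
$$\XX(E)=\frac{e_ke_{k+1}}{\theta_k^2},\qquad k=\lfloor p/2\rfloor.$$
Up to the factor $b$, this is a cross ratio of the kernels of $dx_{k-1},\dots,dx_{k+2}$.

\begin{prop}\label{obs}
Let $E,\tilde E\in\WW^s_b$ be real, with $0<b<1$ or both reversible. If they are smoothly conjugated, then $\XX(\tilde E_n)-\XX(E_n)=O(\Theta_n)$.
\end{prop}

Here and in the proof the constants may depend on $p$ and on the conjugation, but not on $n$.

\begin{proof}
Let $H$ extend the conjugation, and put $H_n=(\tilde\Psi^n)^{-1}\circ H\circ\Psi^n$. It extends the conjugation between $E_n$ and $\tilde E_n$. By Lemma \ref{span}, the maps $H_n\circ F_n$ and $\tilde F_n\circ H_n$ have the same derivative on $\OO_{E_n}$.

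The maps $E_n$ and $\tilde E_n$ approach each other exponentially, so $\Sigma_n\asymp\tilde\Sigma_n$ and $\Theta_n\asymp\tilde\Theta_n$. By (\ref{Psi}), on $\OO_{E_n}$ we have $|\det DH_n|\asymp1$, and the first row of $DH_n$ is $(O(1),O(\Theta_n))$.

Fix a large $n$, and let $e_k,\theta_k$ refer to $E_n$. Let $\zeta_k$ be the differential, at the tip, of the first coordinate of $F_n^k$. Let $\tilde\zeta_k$ be the corresponding covector for $\tilde F_n$, pulled back by $DH_n$. Then
\begin{align}
b_n\theta_{k-1}\zeta_{k-1}+e_k\zeta_k+\theta_k\zeta_{k+1}&=0,\label{lin1}\\
b_n\tilde\theta_{k-1}\tilde\zeta_{k-1}+\tilde e_k\tilde\zeta_k+\tilde\theta_k\tilde\zeta_{k+1}&=0.\label{lin2}
\end{align}
By the chain rule,
$$\tilde\zeta_k=\lambda_k\zeta_k+\mu_k\zeta_{k+1},\qquad\lambda_k=O(1),\quad\mu_k=O(\Theta_n),$$
where $(\lambda_k,\mu_k)$ is the first row of $DH_n$ at the $k$-th point of the orbit. By (\ref{lin1}), $\zeta_{k+2}$ is a combination of $\zeta_k$ and $\zeta_{k+1}$ with bounded coefficients. So $\det DH_n=\lambda_k\lambda_{k+1}+O(\Theta_n)$ at that point. Therefore $|\lambda_k|\asymp1$.

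Define $\omega_k\asymp\pm1$ by $\tilde\theta_{k-1}\lambda_{k-1}=\omega_k\theta_{k-1}$. Subtract $\omega_k$ times (\ref{lin1}) from (\ref{lin2}). The terms with $\zeta_{k-1}$ cancel, because the Jacobians are equal. The coefficients of $\zeta_k$ and $\zeta_{k+1}$ give
$$\tilde e_k\lambda_k=\omega_ke_k+O(\Theta_n),\qquad\tilde\theta_k\lambda_{k+1}=\omega_k\theta_k+O(\Theta_n).$$
Hence
$$\frac{\tilde e_k\tilde e_{k+1}}{\tilde\theta_k^2}=\frac{(\tilde e_k\lambda_k)(\tilde e_{k+1}\lambda_{k+1})}{(\tilde\theta_k\lambda_{k+1})(\tilde\theta_k\lambda_k)}=\frac{\omega_ke_k\cdot\omega_{k+1}e_{k+1}}{\omega_k\theta_k\cdot\omega_{k+1}\theta_k}+O(\Theta_n).\qedhere$$
\end{proof}

For the lower bound we use $W$ as the coordinate on $\WW^s_b$. Define a linear functional on $\mathcal B$ by
$$\ell_b=-D_W\log\Lambda(\bar\alpha(b,W),b,W)\big|_{W=0}.$$
It measures the change of the multiplier along the tangency locus, and it does not depend on $p$. Let $\sigma(b)$ and $V(b)$ be the values of $\sigma$ and $V$ at the H\'enon map in $\WW^s_b$. Let $B_p=\{\|W\|\le p^{-2}\}$. This ball contains the images of all $R_b$.

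\begin{lem}\label{deriv}
On $B_p$ we have $\sigma=\sigma(b)(1+O(1/p))$ and, with $\bar\Lambda=\Lambda(\bar E_b)$,
\begin{align*}
D\log\sigma&=p\,\ell_b+O(1),\\
DR_b&=p\,\sigma(b)\,\big(V(b)\,\ell_b+O(1/p)\big),\\
D\XX&=-2(\bar\Lambda^2-b^2\bar\Lambda^{-2})\,\ell_b+O(1/p).
\end{align*}
\end{lem}

\begin{proof}
By Theorem \ref{hyp}(1), $D\log\Lambda=-\ell_b+O(p^{-2})$ on $B_p$. On the ball $\|W\|<\eps$, the function $\Lambda^p\sigma$ is holomorphic and bounded away from $0$ and $\infty$. This gives both statements about $\sigma$.

By (\ref{V}), $R_b=\sigma Y$, where $Y=V+O(\sigma)$ is bounded and holomorphic on the same ball. So $DR_b=\sigma(Y\,D\log\sigma+O(1))$, and $Y=V(b)+O(p^{-2})$ on $B_p$.

Finally $\XX$ is holomorphic in $W$. By (\ref{limit}) it equals $(\Lambda+b/\Lambda)^2+O(\kappa^{p/2})$.
\end{proof}

So $DR_b$ is almost of rank one, with eigenvalue about $p\sigma\ell_b(V)$ at a fixed point. The next Lemma says that this leading term does not vanish. It is proved in the Appendix.

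\begin{lem}\label{nondeg}
There are $\gamma_0,b_*>0$ such that, for large $p$ and $b\in[0,b_*]\cup\{1\}$,
$$\ell_b(v^3)\ge\gamma_0,\qquad|\ell_{b^p}(V(b))|\ge\gamma_0.$$
At $b=1$ we also have $q+2t_1\le-\gamma_0$ for the H\'enon map.
\end{lem}

Fix $\gamma>0$, independent of $p$, with $4\gamma\|v^3\|\le\gamma_0$ and $4\gamma\|V(b)\|\le\gamma_0$. Define the cone
$$\mathcal C_b=\{\Delta\in\mathcal B:|\ell_b(\Delta)|>\gamma\|\Delta\|\}.$$

\begin{lem}\label{cone}
Let $E,\tilde E$ be as in Proposition \ref{obs}. Suppose that for some $n$ we have $b_n\in[0,b_*]\cup\{1\}$, $W_n,\tilde W_n\in B_p$, and $\tilde W_n-W_n\in\mathcal C_{b_n}$. Then $E$ and $\tilde E$ are not smoothly conjugated.
\end{lem}

\begin{proof}
Let $\Delta_i=\tilde W_i-W_i$, and suppose $\Delta_i\in\mathcal C_{b_i}$ for some $i\ge n$. Integrating $DR_{b_i}$ along the segment gives
$$\Delta_{i+1}=p\,\sigma(b_i)\,\ell_{b_i}(\Delta_i)\,\big(V(b_i)+O(1/p)\big).$$
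By Lemma \ref{nondeg}, $\Delta_{i+1}\in\mathcal C_{b_{i+1}}$ and
$$|\ell_{b_{i+1}}(\Delta_{i+1})|\ge\tfrac12\gamma_0\,p\,\sigma(b_i)\,|\ell_{b_i}(\Delta_i)|.$$
By induction this holds for all $i\ge n$. By Lemma \ref{deriv}, $|\XX(\tilde E_i)-\XX(E_i)|\asymp|\ell_{b_i}(\Delta_i)|$. Also $\Theta_{i+1}\le C\sigma(b_i)\Theta_i$, with $C$ independent of $p$. For $p>2C/\gamma_0$ the ratio $|\XX(\tilde E_i)-\XX(E_i)|/\Theta_i$ therefore tends to infinity. Now apply Proposition \ref{obs}.
\end{proof}

For intermediate Jacobians we first renormalize until the Jacobian is small. We then need a perturbation which arrives in the cone.

\begin{lem}\label{runge}
Let $0<b<1$, and let $n\ge1$ satisfy $b_n\le b_*$. There is a real polynomial $g(v)$ with $g(0)=0$ and $D(R_{b_{n-1}}\circ\dots\circ R_{b_0})(0)\,g\in\mathcal C_{b_n}$.
\end{lem}

\begin{proof}
Let $E$ be the H\'enon map in $\WW^s_b$. Regard a polynomial $g(v)$, constant term included, as a tangent vector to $\NN$. Define $\check R_k$ near $E_k$ by formula (\ref{R}), with $c,\sigma,\tau$ frozen at their values for $E_k$.

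The points $c+\sigma v$, $v\in\D_{20}$, lie in $D_0=\{|x|\le0.4\}$. The values of $\phi_1,\dots,\phi_{p-1}$ lie in $D_1=\{|x|\le5,\ |\mathrm{Re}\,x|\ge0.5\}$. By Lemma \ref{tri}, on $\D_{20}^3$,
$$D\check R_k(E_k)\,g=\frac1{\sigma\tau}\Big(g(c+\sigma v)+O\big(\sup_{D_1}|g|\big)\Big).$$
The set $D_0\cup D_1$ has connected complement. By Runge's theorem, every real polynomial in $v$ is thus a limit of vectors $D\check R_k(E_k)g$, with $g$ a real polynomial. By induction the same holds for the derivative of $\check R=\check R_{n-1}\circ\dots\circ\check R_0$.

Passing to $E^{(p)}$ commutes with affine changes of variable and with multiplication by constants. So near $E$ we have $R^n=\mathcal A\circ\check R$, where $\mathcal A$ is the affine change and constant factor which restore the normalization stated after (\ref{R}).

Choose $k\in\R$ such that $v^3+k$ is tangent to $\WW^s_{b_n}$ at $E_n$. Adding a multiple of $v^3+k$ does not affect the normalization, so $D\mathcal A$ fixes this vector. Hence there are real polynomials $g_i$ with $DR^n(E)g_i\to v^3+k$. By (\ref{expand}), the component of $g_i$ transversal to $\WW^s_b$ tends to $0$. So we may make $g_i$ tangent by changing its constant term, without changing the limit. The cone $\mathcal C_{b_n}$ is open and contains $v^3$. Take $g=g_i-g_i(0)$ with $i$ large.
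\end{proof}

\noindent{\it Proof of Theorem \ref{nonrig}}:
If $b=1$ or $b\le b_*$, apply Lemma \ref{cone} with $n=0$, since $(\tilde s-s)v^3\in\mathcal C_b$. For the other $b$, take $n$ and $g$ from Lemma \ref{runge}. For small $s\ne\tilde s$ the quotient $(\tilde W_n-W_n)/(\tilde s-s)$ is close to a fixed vector of $\mathcal C_{b_n}$, and Lemma \ref{cone} applies again.

Finally, by (\ref{V}) the $W$-coordinate of $E^*_1$ is $\sigma(V(1)+O(1/p))\in\mathcal C_1$. That of the H\'enon map is $0$. This proves the last statement. \qed

\section{Rigidity Classes}\label{classes}

In this section $b=1$ and all maps are reversible. Hence $t_1=t_2$. Let $s_0=10^{-3}p^{-2}$ and $\bar\sigma=\sigma(1)$.

\begin{thm}\label{class}
There is $\gamma_1>0$ such that the following holds for every large $p$. Let $\tilde E\in\WW^s_1$ be real and reversible, with $\|\tilde W\|\le\gamma_1p^{-2}$. Then $\tilde E$ is smoothly conjugated to the map in $\WW^s_1$ with $W=sv^3$ for exactly one $s\in[-s_0,s_0]$. The conjugation extends to a $C^{1+1/3}$ diffeomorphism.
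\end{thm}

The hypothesis holds for $E^*_1$, and for the renormalization of every real reversible map in $\WW^s_1$. We first remove the stable direction which consists of quadratic changes of variable.

\begin{lem}\label{change}
There is $\eps'>0$ with the following property. Let $E\in R(\WW^s_1)$, let $|k-1|\le\eps'$, and let $\chi$ be holomorphic with $|\chi-\mathrm{id}|\le\eps'$ on $\D_{15}$. Then $\tilde E=k\chi^*E\in\WW^s_1$, and $(\chi\times\chi)\circ h_{\tilde E}=h_E$.
\end{lem}

\begin{proof}
The map $E$ is within $O(\kappa^{p/2})$ of $\bar E_1$ on $\D_{20}^3$. So $\tilde E\in\NN$ if $\eps'$ is small. By uniqueness of the $\phi_j$ we have $\tilde E^{(p)}=k\chi^*E^{(p)}$. Put $c_0=\chi^{-1}(c)$. Since $m=O(\sigma^2)$, we get $\tilde c=c_0+O(\sigma^2)$. Up to factors $1+O(\sigma^2)$ we then have
$$\tilde K=k\chi'(c_0)^3K,\qquad\tilde\tau=k\chi'(c_0)^2\tau,\qquad\tilde\sigma=\sigma/\chi'(c_0).$$
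Therefore $R\tilde E=k_1\chi_1^*RE$, where
$$\chi_1(x)=\frac{\chi(\tilde c+\tilde\sigma x)-c}\sigma=x+O(\sigma),\qquad k_1=\frac{k\sigma^2\tau}{\tilde\sigma^2\tilde\tau}=1+O(\sigma^2).$$
By induction all renormalizations of $\tilde E$ lie in $\NN$. The last claim follows from $(\chi\times\chi)\circ\tilde\psi_j=\psi_j\circ(\chi_1\times\chi_1)$.
\end{proof}

For the H\'enon map $(a,1,0)$, the change $\chi(x)=x+s(x^2+a)$ produces
\begin{equation}\label{trivial}
W=s\,(2vw+w^2-4v^3)+O(s^2).
\end{equation}
For reversible $E\in\WW^s_1$ define
$$\hat RE=\chi^*RE,\qquad\chi(x)=x-\tfrac12\sigma t_1(x^2+a').$$
By Lemma \ref{change} this map is again in $\WW^s_1$. By (\ref{V}) and (\ref{trivial}), in the coordinate $W$,
\begin{equation}\label{hat}
\hat RW=\sigma(q+2t_1)\,v^3+O(\sigma^2).
\end{equation}

\begin{lem}\label{shoot}
For $\tilde E$ as in Theorem \ref{class} there is $s\in[-s_0,s_0]$ such that
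$$\|\hat R^n(sv^3)-\hat R^n\tilde W\|\le(Cp\bar\sigma^2)^n\qquad\text{for all }n\ge0.$$
\end{lem}

\begin{proof}
Write $\Delta=\pi(\Delta)v^3+\Delta^\perp$, where $\pi$ is the Taylor coefficient of $v^3$. Let $\Delta$ be the difference of two real reversible points of $B_p$, and $\Delta'$ the difference of their images under $\hat R$. We differentiate (\ref{hat}) as in Lemma \ref{deriv}. With $q+2t_1$ taken at the H\'enon map, this gives
$$\pi(\Delta')=p\bar\sigma\big((q+2t_1)\ell_1(\Delta)+O(\|\Delta\|/p)\big),\qquad\|\Delta'^\perp\|\le Cp\bar\sigma^2\|\Delta\|.$$
Let $\mathcal K^\pm=\{\|\Delta^\perp\|<\pm\gamma'\pi(\Delta)\}$, with $\gamma'$ a small constant. By Lemma \ref{nondeg}, $\Delta\in\mathcal K^\pm$ implies $-\Delta'\in\mathcal K^\pm$.

Put $\Delta_n(s)=\hat R^n(sv^3)-\hat R^n\tilde W$. Let $I^\pm$ be the set of $s\in[-s_0,s_0]$ with $(-1)^n\Delta_n(s)\in\mathcal K^\pm$ for some $n$. These two sets are open and disjoint. If $\gamma_1$ is small, then $\pm s_0\in I^\pm$. So some $s$ belongs to neither set. For this $s$ no $\Delta_n$ lies in either cone, and therefore
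$$\|\Delta_{n+1}\|\le C\|\Delta_{n+1}^\perp\|\le Cp\bar\sigma^2\|\Delta_n\|.\qedhere$$
\end{proof}

\noindent{\it Proof of Theorem \ref{class}}:
Uniqueness follows from Theorem \ref{nonrig}. Let $E$ be the map with $W=sv^3$ given by Lemma \ref{shoot}. We now use the branches $\psi_j\circ(\chi\times\chi)$ which belong to $\hat R$, and keep the notation $\psi_j$, $\Psi^n_{\mathbf j}$ for them. By Lemma \ref{change} they define the same Cantor sets with the same coding. Put
$$\vartheta_1=\bar\sigma^2/C,\qquad\vartheta_2=C\bar\sigma,\qquad\nu=Cp\bar\sigma^2.$$
By (\ref{branch}), $\|D\psi_j\|\le\vartheta_2$ and $\|(D\psi_j)^{-1}\|\le1/\vartheta_1$. The branches are bounded holomorphic functions of $W$. So those of $\hat R^nE$ and $\hat R^n\tilde E$ differ by $O(\nu^n)$.

The pieces $\Psi^n_{\mathbf j}(\D_{10}^2)$ of level $n$ are pairwise disjoint. By the bound on the inverse derivatives, they cover the complex $\vartheta_1^n$-neighborhood of $\OO_E$. Define $h_n=\tilde\Psi^n_{\mathbf j}\circ(\Psi^n_{\mathbf j})^{-1}$ on these pieces. Then $h_0=\mathrm{id}$, and $h_n\to h$ on $\OO_E$. At a point $z=\Psi^n_{\mathbf j}(\psi_j(Z))$ of a piece of level $n+1$,
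$$|h_{n+1}(z)-h_n(z)|=|\tilde\Psi^n_{\mathbf j}(\tilde\psi_j(Z))-\tilde\Psi^n_{\mathbf j}(\psi_j(Z))|\le C(\vartheta_2\nu)^n.$$

Choose smooth functions $f_n$ on $\R^2$ which equal $1$ on $\OO_E$ and are supported within distance $\frac12\vartheta_1^{n+1}$ of it, with $\|D^if_n\|\le C\vartheta_1^{-i(n+1)}$ for $i\le2$. Put
$$H=\mathrm{id}+\sum_{n\ge0}f_n\cdot(h_{n+1}-h_n).$$
By the Cauchy inequalities, the $n$-th term has $C^i$ norm at most $C(\vartheta_2\nu)^n\vartheta_1^{-i(n+1)}$ for $i\le2$. By interpolation, its $C^{1+1/3}$ norm is at most a constant times the $n$-th power of
$$\vartheta_2\nu/\vartheta_1^{4/3}=O(p\,\bar\sigma^{1/3}).$$
This number is less than $1$ for large $p$. So $H$ is a $C^{1+1/3}$ extension of $h$.

In the same way $h^{-1}$ has an extension $\tilde H$. By Lemma \ref{span}, $D(\tilde H\circ H)$ is the identity on $\OO_E$. Thus $H$ is injective on $\OO_E$ and a local diffeomorphism at each of its points. It is therefore a diffeomorphism on a neighborhood. \qed

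\section{Appendix}

\subsection*{Proof of Proposition \ref{tang}}
Put $\mu=1/(1+b)$, $\theta=1-\mu\in[0,\frac12]$, $y_n=\mu x_n$ and $A=\mu^2a$. The H\'enon recurrence becomes
$$y_n^2=A+\mu y_{n+1}+\theta y_{n-1}.$$
Call a bounded real sequence \emph{admissible} if it solves this equation for $n\ne0$ and
\begin{equation}\label{adm}
y_{\pm1}\le-1,\qquad y_n\ge\tfrac{17}{16}\quad(n\ge2),\qquad y_n\ge\tfrac58\quad(n\le-2).
\end{equation}
By Lemma \ref{tri}, such a sequence is determined by $(y_0,A,\theta)$, and it continues analytically in these parameters. So $G$ is defined.

Define the continued fractions $r_{\pm n}=1/(2y_{\pm n}-\mu\theta\,r_{\pm(n+1)})$, $n\ge1$. Since $\mu\theta\le\frac14$,
$$-\tfrac12\le r_{\pm1}<0,\qquad0<r_n\le\tfrac12\quad(n\ge2),\qquad0<r_n\le1\quad(n\le-2).$$
Put $\xi_0=\eta_0=1$ and, for $n\ge1$,
\begin{align*}
\xi_n&=\theta^nr_1\cdots r_n,&\xi_{-n}&=\mu^nr_{-1}\cdots r_{-n},\\
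\eta_n&=\mu^nr_1\cdots r_n,&\eta_{-n}&=\theta^nr_{-1}\cdots r_{-n}.
\end{align*}
Then $\xi_n=\partial x_n/\partial x_0$. For $n\ne0$ the $\eta_n$ solve the adjoint equation $\eta_{n-1}-2x_n\eta_n+b\eta_{n+1}=0$. Multiply the linearized equations by $\eta_n$ and sum. For a perturbation $\dot E$, and for the second derivative in $t$, this gives
\begin{equation}\label{var}
\dot G=\sum_n\eta_n\dot E(x_{n-1},x_n,x_{n+1}),\qquad G''=-2\sum_n\eta_n\xi_n^2.
\end{equation}
We have $|\xi_n|\le1$ and
$$\sum_{n\ne0}|\eta_n|\le\frac\mu{2-\mu}+\frac\theta{2(1-\theta)}\le\mu+\theta=1.$$
The first inequality is strict if $y_1<-1$. In that case $\partial_aG>0$ and $G''<0$.

Now assume $G=G'=0$. We show that (\ref{adm}) holds with a uniform margin. Put $P=-y_1$ and $Q=-y_{-1}$. The two conditions read
$$A=y_0^2+\mu P+\theta Q,\qquad2y_0=\mu\theta(r_1+r_{-1}).$$
Hence $A\ge1$ and $-\frac18\le-\frac12\mu\theta\le y_0\le0$. The number $S=\sup|y_n|$ satisfies $S^2\le A+S\le2S+\frac1{64}$. So $S\le2.01$ and $A\le2.03$. The recurrence gives, in turn:
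\begin{itemize}
\item $P^2\ge1+\frac{17}{32}-\frac1{16}$, so $P\ge1.18$.
\item $Q^2=A+\mu y_0+\theta y_{-2}\ge A\ge1.09$.
\item $y_n\ge1.43$ for $n\ge3$, and $y_n\ge1.27$ for $n\le-3$.
\item $y_2^2\ge(\mu-\theta)P+\theta Q+\mu y_3\ge2.43\mu$, so $y_2\ge1.1$ and $y_2\ge1.55\mu$.
\item $y_{-2}^2\ge\mu(P-Q)+\theta(Q+y_{-3})\ge\mu(P-Q)+2.27\theta$.
\end{itemize}
Suppose $y_{-2}\le0.65$. Then $Q^2\le2.03+0.325$, so $P+Q\le3.55$. Moreover
$$P^2-Q^2=\mu y_2-\theta y_{-2}-(\mu-\theta)y_0\ge1.55\mu^2-0.65\theta>0.$$
Using $\mu^3\ge1-3\theta$, we get $\mu(P-Q)\ge(1.55-5.3\theta)/3.55\ge0.436-1.5\theta$. Then $y_{-2}^2\ge0.436>0.65^2$, a contradiction. So $y_{-2}>0.65$.

Let $Z$ be the set of $(y_0,A,\theta)$ which have an admissible sequence with $G=G'=0$. It is compact, since the sequences are uniformly bounded and the conditions pass to pointwise limits. By the margin and the implicit function theorem, it is locally an analytic graph over $\theta$. So $Z$ is a covering of $[0,\frac12]$. Over $\theta=0$ it contains the orbit
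$$\dots,\ \sqrt{2-\sqrt2},\ -\sqrt2,\ 0,\ -2,\ 2,\ 2,\dots$$
of $y^2-2$. The sheet through this point has the required properties. At $b=1$ the two halves of the orbit solve the same equations with the same signs, so they agree by Lemma \ref{tri}. \qed

\subsection*{Proof of Lemma \ref{nondeg}}
The coefficients of $V$ are uniformly Lipschitz on $\NN$, and $\ell_b$ is continuous in $b$. So it suffices to work at $\bar E_0$ and $\bar E_1$ and to let $p\to\infty$. Along the tangency locus with $W=sg(v)$, formula (\ref{var}) gives the following derivatives at $s=0$:
\begin{equation}\label{ell}
\dot a=-\frac{\sum\eta_ng(\bar x_n)}{\sum\eta_n},\qquad\dot\beta=\frac{\dot a+g(\beta)}{2\beta-1-b},\qquad(\Lambda+b/\Lambda)^{\textstyle\cdot}=2\dot\beta-g'(\beta).
\end{equation}

\smallskip\noindent\emph{The case $b=0$.} Here $\beta=2$, $\Lambda=4$, $\eta_n=-4^{-n}$ for $n\ge1$, and $\eta_n=0$ for $n<0$. For $g=v^3$ we get $\dot a=-2$, $\dot\beta=2$ and $\dot\Lambda=-8$. So $\ell_0(v^3)=2$.

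For $W=sw^2/2$ the tangent orbit is $0,-\beta,\beta,\beta,\dots$. Subtracting its first two equations gives $\beta=2$, so $\Lambda=4/(1+2s)$. Hence $\ell_0(w^2/2)=2$.

We have $E^{(p)}=\phi_1-v^2+2$, where $\phi_1$ depends only on $w$. So $c=q=t_1=0$. With $w=2\cos\vartheta$ and $\varphi=\pi-\vartheta/2$ we have $\phi_1=-2\cos(2^{2-p}\varphi)$. At $w=0$ the function $\varphi(w)$ has $\varphi=3\pi/4$, $\varphi'=1/4$ and $\varphi''=0$. Thus $t_2=\phi_1''/\phi_1'\to\varphi'/\varphi=1/(3\pi)$, and $\ell_0(V)\to2/(3\pi)$.

\smallskip\noindent\emph{The case $b=1$.} Now $\eta_n=\xi_n=\xi_{-n}$ and $A\ge P=Q$. From $P^2\ge P+(1.1-\frac18)/2$ we get $P\ge1.35$. Then $y_n\ge1.55$ for $n\ge3$, and $y_2^2\ge(P+y_3)/2\ge1.45$. In the original variable,
$$2.7\le-\bar x_1\le4.02,\qquad\bar x_n\ge2.4\quad(n\ge2),\qquad\beta\ge3.1.$$
The ratios $\rho_n=\xi_n/\xi_{n-1}$ satisfy $\rho_n=1/(2\bar x_n-\rho_{n+1})$. So $0<\rho_n\le0.22$ for $n\ge2$, and $0.12\le-\xi_1\le0.19$. It follows that $\xi_n<0$ for $n\ne0$, and
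$$\sum_{n\ge2}|\xi_n|\le0.283\,|\xi_1|,\qquad\sum_{n\ne0}|\xi_n|\le\tfrac12,\qquad\sum_{n\ne0}\xi_n^2\le0.08.$$

The number $N=\sup\bar x_n$ satisfies $N^2\le\bar a+2N$, so $\bar x_n\le\beta$. For $g=v^3$, formula (\ref{ell}) gives
$$\dot a+\beta^3=\frac{\sum\xi_n(\beta^3-\bar x_n^3)}{\sum\xi_n}\le2\beta^3+\frac1{32}.$$
Therefore
$$(\Lambda+1/\Lambda)^{\textstyle\cdot}\le\frac{2\beta^3+1/32}{\beta-1}-3\beta^2=\frac{1/32-\beta^2(\beta-3)}{\beta-1}<0.$$
So $\ell_1(v^3)>0$.

A change of variable preserves both the tangency and the multiplier. By (\ref{trivial}), $\ell_1(2vw+w^2-4v^3)=0$. Since $t_1=t_2$, we get
$$\ell_1(V)=(q+2t_1)\,\ell_1(v^3).$$
It remains to estimate $q+2t_1$.

Let $M$ be the inverse of the tridiagonal matrix, indexed by $n\ge1$, with diagonal entries $2\bar x_n$ and off-diagonal entries $-1$. Its norm on $\ell^\infty$ is at most $1/2.8<0.36$, and $M_{11}=\xi_1$. Differentiate $T^{(p)}=1/\det(-J)$. By Lemma \ref{tri} and dominated convergence,
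$$\lim_{p\to\infty}t_1=-2\sum_{n\ge1}M_{nn}\xi_n\le-2|\xi_1|\big(|\xi_1|-0.36\cdot0.283\big)\le-0.0043.$$

By (\ref{var}), $G''=-2\sum\xi_n^3$, for all $t$ near $\bar x_0$. Hence $\lim K=\sum\xi_n^3\ge0.98$, and $G'''=-6\sum_{n\ne0}\xi_n^2\xi_n'$. For $n\ge1$ we have $\xi_n'=-2\sum_jM_{nj}\xi_j^2$, so $|\xi_n'|\le2\cdot0.36\cdot0.19^2\le0.026$. Thus
$$\lim_{p\to\infty}|q|\le0.08\cdot0.026/0.98\le0.0022.$$
Altogether $q+2t_1<-0.006$ for large $p$. \qed

\begin{thebibliography}{CLPY}
\bibitem[AA]{AA} S. Aubry, G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, Physica D 43 (1990).
\bibitem[AI]{AI} Z. Arai, Y. Ishii, On parameter loci of the H\'enon family, Comm. Math. Phys. 361 (2018).
\bibitem[CEK]{CEK} P. Collet, J.-P. Eckmann, H. Koch, Period doubling bifurcations for families of maps on $\R^n$, J. Stat. Phys. 25 (1981).
\bibitem[CLM]{CLM} A. de Carvalho, M. Lyubich, M. Martens, Renormalization in the H\'enon family, I: universality but non-rigidity, J. Stat. Phys. 121 (2005).
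\bibitem[CLPY]{CLPY} S. Crovisier, M. Lyubich, E. Pujals, J. Yang, A priori bounds for H\'enon-like renormalization, preprint (2024).
\bibitem[DGG]{DGG} A. Delshams, M. Gonchenko, S. Gonchenko, On dynamics and bifurcations of area-preserving maps with homoclinic tangencies, arXiv:1407.5473.
\bibitem[EEW]{EEW} J.-P. Eckmann, H. Epstein, P. Wittwer, Fixed points of Feigenbaum's type for the equation $f^p(\lambda x)\equiv\lambda f(x)$, Comm. Math. Phys. 93 (1984).
\bibitem[EKW]{EKW} J.-P. Eckmann, H. Koch, P. Wittwer, A computer-assisted proof of universality for area-preserving maps, Mem. Amer. Math. Soc. 47 (1984).
\bibitem[GJM]{GJM} D. Gaidashev, T. Johnson, M. Martens, Rigidity for infinitely renormalizable area-preserving maps, Duke Math. J. 165 (2016).
\bibitem[GT]{GT} J.-M. Gambaudo, C. Tresser, How horseshoes are created, in: Instabilities and Nonequilibrium Structures III, Kluwer, 1991.
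\bibitem[H]{H} P. Hazard, H\'enon-like maps with arbitrary stationary combinatorics, Ergodic Theory Dynam. Systems 31 (2011).
\bibitem[L]{L} D. Str\"angberg, On the invariant Cantor sets of period doubling type of infinitely renormalizable area-preserving maps, arXiv:1701.06418.
\bibitem[Mac]{Mac} R. S. MacKay, Renormalisation in Area-Preserving Maps, World Scientific, 1993.
\bibitem[Me]{Me} J. D. Meiss, Class renormalization: islands around islands, Phys. Rev. A 34 (1986).
\bibitem[MPW]{MPW} M. Martens, L. Palmisano, B. Winckler, The rigidity conjecture, arXiv:1612.08939.
\bibitem[MR]{MR} L. Mora, N. Romero, Persistence of homoclinic tangencies for area-preserving maps, Ann. Fac. Sci. Toulouse Math. 6 (1997).
\bibitem[PT]{PT} J. Palis, F. Takens, Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations, Cambridge University Press, 1993.
\bibitem[SDM]{SDM} D. Sterling, H. R. Dullin, J. D. Meiss, Homoclinic bifurcations for the H\'enon map, Physica D 134 (1999).
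\bibitem[Y]{Y} J. Yang, On regular H\'enon-like renormalization, arXiv:2411.08317.
\bibitem[Z]{Z} A. B. Zisook, Universal effects of dissipation in two-dimensional mappings, Phys. Rev. A 24 (1981).
\end{thebibliography}

\end{document}
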